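\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\per}{\mathrm{per}}
\newcommand{\rk}{\mathrm{rank}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Db}{\overline{\Delta}}
\newcommand{\Gh}{\widehat{\Gamma}}

\title{Equations over free groups in a fixed number of unknowns: a polynomial bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Using Stallings foldings to rewrite a solution in terms of a bounded number of words, we show that a solvable system of equations in a fixed number of unknowns over a free group has a solution whose length is polynomial in the size of the system. It follows that such systems can be solved in polynomial time. We prove the same for word equations over free monoids. An example shows that the degree of the length bound must grow with the number of unknowns.
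\end{abstract}

\section{Introduction}

Makanin \cite{Mak77,Mak82} proved that the solvability of equations is decidable in free monoids and in free groups. Both problems lie in PSPACE \cite{Pl,Gut} and both are NP-hard. Over free groups this hardness already occurs for quadratic equations \cite{KLMT}. The hard instances use more and more unknowns, which leaves the question of what happens when the number of unknowns is fixed.

Polynomial time algorithms have been found in several cases. Over free groups, equations in one unknown were treated by Bormotov, Gilman and Myasnikov \cite{BGM} and by Ferens and Je\.z \cite{FJ}, quadratic equations in a fixed number of unknowns by Ol'shanskii \cite{Ol}, and the equations $w(x,y)=u$ by Ciobanu \cite{Ci}. Word equations in two unknowns were treated by Charatonik and Pacholski \cite{CP}, and by Ilie and Plandowski \cite{IP}, who gave a quadratic bound on the length of a shortest solution. To our knowledge the question has remained open for general equations in two unknowns over a free group, for $w(x_1,\ldots,x_k)=u$ with $k\geq3$, and for word equations in three unknowns (see \cite{Je1}).

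We answer it for every number of unknowns. Fix $k$ and a free group $F$ of finite rank. We prove that \emph{a solvable system of size $n$ in $k$ unknowns over $F$ has a solution of length at most $n^c$}, where $c$ depends only on $k$ and $F$ (Theorem \ref{thm:length}). We deduce that \emph{such systems can be solved in deterministic polynomial time} (Theorem \ref{thm:time}). Both statements also hold for word equations. The proof is by contradiction and gives no value for $c$.

Our use of Stallings graphs draws on Touikan's treatment of $w(x,y)=u$ in \cite{To}. There a solution of rank two is carried by Nielsen moves to a terminal pair, which is read off a Stallings graph, and the equation is rewritten along the way. The length of the terminal pair is then bounded in terms of $u$ alone, however long $w$ is. We too rewrite a solution in terms of boundedly many words, and then bound these words in terms of the coefficients. For a general system, however, folding to the end may make the rewritten equations far too long. In Section \ref{sec:straight} we show that one can stop after a polynomial amount of folding and still account for every cancellation. In Section \ref{sec:min} we use this to shorten solutions.

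Other tools are borrowed as well. The folding argument combines \cite{St} with Nielsen's method relative to subgroups, as in \cite{We}. Reading lengths from a valuation goes back to Morgan and Shalen \cite{MS}, and discarding equations by means of matrices to Guba \cite{Gub}. Locally determined factorizations of words are used in \cite{KMP,Pl,Je2}. Lemma \ref{lem:exp} is a version of the bound on the exponent of periodicity due to Bulitko and to Ko\'scielski and Pacholski \cite{KP}.

\subsection{Equations and cancellation}

Let $A$ be a basis of $F$. We identify elements of $F$ with reduced words, and write $U\wedge V$ for the longest common prefix of $U$ and $V$. The \emph{size} $n\geq2$ of a system $S$ in the unknowns $x_1,\ldots,x_k$ is its total number of letters. The \emph{length} of a solution $h$ is $\sum|h(x_i)|$, and $h$ is \emph{minimal} if no solution is shorter. For word equations the solutions take values in the free monoid $A^*$, and all mention of inverses should be ignored.

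A product $g_1\cdots g_m$ determines a path through the points $o_j=g_1\cdots g_j$ of the Cayley tree. The geodesics $[o_{j-1},o_j]$ are its \emph{sides}, and their union is the \emph{tree of the product}. The \emph{nodes} of this tree are the $o_j$ and the branch points. They divide it into \emph{segments}. Any two nodes lie on some $[o_i,o_j]$, and every node on $[o_i,o_j]$ is the projection of some $o_l$. So the distance between two nodes is a difference of two Gromov products of the points $o_j$.

\begin{defn}
Fix a finite list of words, called \emph{blocks}. An \emph{expression} is a formal product $c_0Y_1^{\pm1}c_1\cdots Y_N^{\pm1}c_N$ of blocks $Y_i$ and words $c_i$, called \emph{constants}, which spells a reduced word without any cancellation. A \emph{literal system} is a set of equalities between expressions that spell the same word. It is \emph{tight} if the blocks cannot be replaced by other words, none longer and at least one shorter, so that the equalities still hold letter by letter.
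\end{defn}

A literal system can also be read as a system of equations whose unknowns are the blocks.

Let $h$ be a solution of $S$ over $F$. Each equation becomes a product equal to $1$, whose path is closed. Choose an expression for each segment of the trees of these products, using a single constant if the segment lies on the side of a coefficient. Discard unused blocks. Each occurrence of $x_i$ now gives an expression for $h(x_i)$. Equating these expressions, for each $i$, gives a literal system \emph{associated to $h$}. For word equations we simply choose an expression for each $h(x_i)$ and substitute it in $S$.

\begin{lem}\label{lem:assoc}
Every solution of an associated literal system gives a solution of $S$, by evaluating the expressions for the $h(x_i)$. If $h$ is minimal, the literal system is tight.
\end{lem}
\begin{proof}
A closed path in a tree has trivial label, whatever elements of $F$ are put on the segments. This proves the first claim. The second follows because every block occurs in an expression for some $h(x_i)$.
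\end{proof}

\subsection{Periods}

The two theorems on words that we use can be found in \cite{Lo}. We write $\per(Y)$ for the least period of $Y$, and a \emph{position} in $Y$ is the end of a prefix. By the theorem of Fine and Wilf, if $Y$ has period $p$ and a factor of $Y$ of length at least $p+q$ has period $q$, then $Y$ has period $\gcd(p,q)$.

\begin{lem}\label{lem:words}
\begin{itemize}
\item[(i)] The prefix of $Y$ of length $\min(|Y|,2\per(Y))$ has the same least period as $Y$.
\item[(ii)] If $3\leq\delta<\per(Y)$, then $Y$ has a factor of length $\delta$ whose least period exceeds $\delta/3$.
\item[(iii)] Every word $z$ with $|z|\geq2$ has a \emph{critical position} with the following property. For any word $Y$, the positions of $Y$ at which it can be placed so that $z$ and $Y$ agree where they overlap are at least $\per(z)$ apart.
\end{itemize}
\end{lem}
\begin{proof}
Item (i) follows from the theorem of Fine and Wilf. If (ii) failed, the same theorem would pass a period $q\leq\delta/3$ from each factor of length $\delta$ to the next.

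The Critical Factorization Theorem gives $z=z_1z_2$ such that every nonempty word comparable with $z_1$ in the suffix order and with $z_2$ in the prefix order has length at least $\per(z)$. The factor of $Y$ between two positions as in (iii) is such a word.
\end{proof}

\subsection{Orders of magnitude}\label{sec:orders}

Fix sequences of integers $n_j\to\infty$ and $L_j\geq n_j^{\,j}$, and a nonprincipal ultrafilter on the indices $j$. Unless a statement gives explicit bounds, our objects are sequences indexed by $j$, and assertions hold for almost all $j$. We suppress the index. A number $x$ is
\begin{itemize}
\item \emph{bounded} if $|x|\leq C$ for some constant $C$;
\item \emph{polynomial} if $|x|\leq n^C$ for some constant $C$;
\item \emph{moderate} if $|x|\leq n^CL$ for some constant $C$;
\item \emph{negligible} if $|x|\leq L/n^C$ for every constant $C$.
\end{itemize}
A word is moderate or negligible if its length is. The quotient of a moderate number by a non-negligible one is polynomial.

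A \emph{family} is a set of polynomial cardinality, and a member of it is a sequence of elements. The largest element is itself a member. So if all members of a family of numbers are polynomial, or negligible, then so is their sum. A family of numbers \emph{takes few values} if all its members are at negligible distance from a set of bounded cardinality.

\begin{defn}
A family of reduced words \emph{has a base} if its members can be given expressions with boundedly many distinct blocks in total, where the blocks are moderate, the constants are negligible, and the number $N$ of occurrences is polynomial. It has \emph{bounded type} if $N$ can be taken bounded.
\end{defn}

Negligible blocks will always be absorbed into the constants. Having a base is preserved by bounded unions, by inversion, and by concatenating polynomially many members without cancellation. If words of bounded type are cut at positions that take few values, the parts have bounded type: it suffices to split the blocks just before and just after each cluster of positions.

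\section{Words in a bounded number of elements of $F$}\label{sec:straight}

This section is devoted to the following theorem. Throughout it we include the inverses of blocks among the blocks.

\begin{thm}\label{thm:base}
Let $r$ be a constant and let $g_1,\ldots,g_r\in F$ be moderate. Let $\W$ be a family of elements of $F$, each given as a product of polynomially many $g_i^{\pm1}$. Then $\W$ has a base.
\end{thm}

\subsection{Lengths}

Choose distinct lines $\ell_a\subset\Q^2$ for $a\in A^{\pm1}$, and let $\Pi_a$ be the projection onto $\ell_a$ along $\ell_{a^{-1}}$. Define
\begin{equation}\label{eqn:rho}
\rho:F\to SL_2(\Q(t)),\qquad \rho(a)=t\,\Pi_a+t^{-1}\Pi_{a^{-1}}.
\end{equation}
If $g=a_1\cdots a_m$ is reduced then $\Pi_{a_1}\cdots\Pi_{a_m}\neq0$. So the largest degree in $t$ of an entry of $\rho(g)$ is $|g|$. In particular $\rho$ is faithful.

\begin{defn}
A family of numbers is \emph{tame} if, up to negligible errors, its members are integer combinations, with polynomial coefficients, of boundedly many moderate real numbers.
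\end{defn}

The lengths of the words in a family with a base are clearly tame.

\begin{lem}\label{lem:tame}
The lengths of the members of a family $\W$ as in Theorem \ref{thm:base} are tame.
\end{lem}
\begin{proof}
Let $M$ be the group of all integer combinations of these lengths with polynomial coefficients, and put $D=4r$. The entries of $\rho(g_i)^{-1}$ are, up to sign, entries of $\rho(g_i)$. Hence every $x\in M$ is the degree in $t$ of a nonzero value $p/q$, where $p,q$ are polynomials over $\Q$, of polynomial degree, evaluated at the $D$ entries of the $\rho(g_i)$.

Take $x_0,\ldots,x_D\in M$, given by $p_i/q_i$ of degrees at most $e$. The $H^{D+1}$ polynomials
\[\prod_i p_i^{\alpha_i}q_i^{H-\alpha_i},\qquad 0\leq\alpha_i<H,\]
lie in a space of dimension at most $((D+1)eH+1)^D$. For some polynomial $H$ they are therefore linearly dependent over $\Q$. After evaluation, two of them must have the same degree in $t$. So $x_0,\ldots,x_D$ satisfy a nontrivial integer relation with polynomial coefficients.

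We can thus choose a maximal list $\beta_1,\ldots,\beta_d\in M$ satisfying no such relation. Every $x\in M$ is then a combination of the $\beta_i$ with a unique coordinate vector in $\Q^d$ having polynomial numerators and denominators. It remains to find a polynomial common denominator for the lengths $y_1,y_2,\ldots$ of the members of $\W$.

Let $Q$ bound the denominator of each of their coordinate vectors. Let $Q'$ do the same for each sum $\sum m_iy_i$ with $0\leq m_i\leq Q$. Both can be taken polynomial, since the worst case is an element of $M$. Let $e_l$ be the exponent of the subgroup of $(\Q/\Z)^d$ generated by the coordinate vectors of $y_1,\ldots,y_l$. Suppose that $l$ is the first index with $e_l>Q'$. Then $e_l\leq QQ'$ is polynomial. An element of order $e_l$ is a combination of these vectors with coefficients $0\leq m_i\leq Q$. By uniqueness this combination is the coordinate vector of $\sum m_iy_i$, so $e_l\leq Q'$, a contradiction.
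\end{proof}

Given a bounded set of negligible words $Z$, a \emph{run} is a factor of a power of one of them. By the theorem of Fine and Wilf, two runs that overlap in a non-negligible word combine into a run.

\begin{lem}\label{lem:gap}
\begin{itemize}
\item[(i)] For a tame family of nonnegative numbers there is a non-negligible $\lambda\leq L$ such that every member is negligible or at least $\lambda$.
\item[(ii)] A family of runs with tame lengths has a base.
\end{itemize}
\end{lem}
\begin{proof}
Write the members, up to negligible errors, as $\sum_{i=1}^d q_i\beta_i$ with $|q_i|\leq Q$. Any $d+1$ coefficient vectors satisfy a nontrivial integer relation with coefficients at most $Q'=d!\,Q^d$. If (i) fails, we can choose non-negligible members $x_0,\ldots,x_d$ with $x_{i+1}<x_i/(2dQ')$. No nontrivial combination of these with integer coefficients at most $Q'$ is negligible, a contradiction.

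For (ii), put $\beta=\lambda/(2dQ)$ and write $\beta_i=m_i\beta+\gamma_i$ with $m_i\in\Z$ and $0\leq\gamma_i<\beta$. Up to a negligible error, a length $x\geq\lambda$ equals
\[m\beta+\sum|q_i|\gamma_i',\]
where $\gamma_i'$ is $\gamma_i$ or $\beta-\gamma_i$ according to the sign of $q_i$. The integer $m$ is polynomial. It is positive because the sum is at most $\lambda/2$.

Let $\eta$ be a negligible bound for the errors plus the lengths $|Z|$. For each $Z$, and each of the numbers $\gamma=\beta,\gamma_i,\beta-\gamma_i$, take as a block the longest power of $Z$ of length at most $\max(0,\gamma-\eta)$. The corresponding product of blocks fits inside the given run and covers all but a negligible part of it.
\end{proof}

\subsection{Common prefixes}

\begin{lem}\label{lem:shift}
If $\U$ has bounded type, the numbers $|U\wedge V|$, for $U,V\in\U$, take few values.
\end{lem}
\begin{proof}
Otherwise there are arbitrarily many pairs whose values differ by non-negligible amounts. Among them we can find three pairs $(U_i,V_i)$ as follows. The $U_i$ have the same sequence of blocks, and so do the $V_i$. The common prefix ends in the same block occurrence $Y$ of $U_i$ and the same block occurrence $Y'$ of $V_i$, at a non-negligible distance from their ends.

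In the $i$th pair let the letter $Y(m)$ be opposite $Y'(m+o_i)$. The offsets $o_i$ differ by negligible amounts. There are $a<l_1<l_2<l_3$, with non-negligible differences, such that $Y(m)=Y'(m+o_i)$ holds for $a\leq m<l_i$ and fails for $m=l_i$. In particular the $o_i$ are distinct.

Up to negligible margins, $Y$ has period $|o_2-o_3|$ on $[a,l_2]$ and period $|o_1-o_3|$ on $[a,l_1]$. It therefore has the latter period on $[a,l_2]$ as well. Hence
\[Y(l_1)=Y(l_1+o_1-o_3)=Y'(l_1+o_1),\]
a contradiction.
\end{proof}

\begin{prop}\label{prop:prefix}
If $\U$ has a base, then so does the family of all words $U\wedge V$ and $(U\wedge V)^{-1}U$ with $U,V\in\U$.
\end{prop}
\begin{proof}
We cut the words into polynomially many pieces, and then fold over the alphabet of pieces.

\emph{Step 1: the cuts.} Define runs using the periods of those blocks whose least period is negligible. Choose a non-negligible integer $\delta$ such that every block has length at least $3\delta$, and every block which is not a run has least period at least $3\delta$. In each block of the latter kind choose a \emph{marker}, that is, a factor of length $\delta$ and least period greater than $\delta/3$.

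Call a position of $U\in\U$ \emph{periodic} if it is preceded by a run of length $\delta$. A position is a \emph{cut} if it ends an occurrence of a marker, or if exactly one of it and the previous position is periodic. This depends only on the preceding $\delta+1$ letters. The cuts divide $U$ into \emph{pieces}. There are polynomially many, since occurrences of a marker are more than $\delta/3$ apart and maximal runs overlap negligibly.

In an occurrence of a block $Y$, the cuts beyond position $\delta$ depend only on $Y$. We claim that the other cuts take few values. For a marker ending there, the critical position lies within $\delta$ of the start of $Y$, or within $\delta$ of the end of the previous block, or in the constant between them. So Lemma \ref{lem:words}(iii) applies. For the end of a run, the cut is negligibly close to the start of $Y$ or to the end of the longest prefix of $Y$ which is a run. Finally, a cut may lie $\delta$ letters after the start of a maximal run. That start is negligibly close to the start of $Y$, or to the start of the longest suffix of the previous block which is a run. This proves the claim.

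The pieces between the cuts beyond position $\delta$ in $Y$ form a sequence $Y^\sharp$ depending only on $Y$. Call all other occurrences of pieces \emph{special}. A special piece starting at a periodic position is a run of tame length followed by at most one letter. Any other special piece has neither a cut nor a periodic position in its interior, so it meets at most two blocks. By the claim, these other pieces have bounded type. Thus the special pieces have a base, by Lemma \ref{lem:gap}(ii).

\emph{Step 2: folding.} Regard the distinct pieces as a basis of a new free group. Each $U\in\U$ gives a positive word $U^\sharp$, which lies in the subgroup generated by the special pieces and the words $Y^\sharp$. The Stallings graph of this subgroup consists of a loop at the base vertex for each special piece, and boundedly many other arcs between branch vertices and the base vertex.

The paths reading $U^\sharp$ and $V^\sharp$ can separate only at an end of an arc or loop. Hence we can write
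\[U=WuU',\qquad V=WvV',\]
where $W$ comes from $U^\sharp\wedge V^\sharp$ and $u,v$ are the next pieces, taken to be empty if there are none. The words $W,U',V'$ have a base, and each of $u,v$ is special or belongs to a bounded set.

If $u$ is a proper prefix of $v$, then its end is not a cut of $V$, so it is the end of $U$. It follows that in all cases $U\wedge V=W(u\wedge v)$.

\emph{Step 3: the last pieces.} It remains to cut $u$ and $v$ at the end of $u\wedge v$. If $u$ has bounded type put $u^+=u$. If $u$ is a run followed by at most one letter, let $u^+$ be the periodic continuation of that run to a fixed moderate length, greater than the lengths of all pieces. The words $u^+$ have bounded type, so $l=|u^+\wedge v^+|$ takes few values by Lemma \ref{lem:shift}. Up to one letter,
\[|u\wedge v|=\min(l,|u|,|v|),\]
and this is tame.

If $u$ is of the second kind, its two parts are runs of tame length, up to one letter. If $u$ and $v$ both have bounded type, we cut $u$ at $l$. In the remaining case, the prefix of $u$ of length $l$ is a run. We cut $u$ at $l$, and then cut this run at a tame position if necessary. In each case the parts have a base, and $v$ is treated in the same way.
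\end{proof}

\begin{cor}\label{cor:prod}
If $\U$ has a base, then so do the reduced products of a bounded number of members of $\U^{\pm1}$. If, for a family of products with polynomially many factors, the labels of all the geodesics $[o_i,o_j]$ have a base, then so do the labels of the segments.
\end{cor}
\begin{proof}
The reduced form of $U^{-1}V$ is the inverse of $(U\wedge V)^{-1}U$ followed by $(U\wedge V)^{-1}V$. This gives the first claim. The part of a side $[o_{j-1},o_j]$ preceding a node is the common prefix of this side and some $[o_{j-1},o_l]$, and a segment is a quotient of two such parts.
\end{proof}

\subsection{Folding a polynomial amount}

We now begin the proof of Theorem \ref{thm:base}, by induction on $r$. The case $r=0$ is trivial. We may assume that the $g_i$ are nontrivial. By Corollary \ref{cor:prod} we may conjugate them so that $g_1$ is cyclically reduced. We also assume that $\W$ contains the $g_i$. Fix a non-negligible $\epsilon\leq L$, to be chosen later.

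\begin{defn}
A \emph{carrier} is a connected based graph $\Gamma$ of rank $r$, with boundedly many edges labeled by nonempty moderate reduced words, together with a subgraph $\Delta$ containing the base vertex and based loops $\xi_1,\ldots,\xi_r$ of polynomial length. We require that:
\begin{itemize}
\item the label of each edge of $\Delta$ has least period at most $\epsilon$;
\item after reducing the labels of its maximal subpaths in $\Delta$, the loop $\xi_i$ spells the reduced word $g_i$;
\item every edge outside $\Delta$ is crossed by some $\xi_i$.
\end{itemize}
\end{defn}

The rose labeled by the $g_i$, with $\Delta$ its vertex, is a carrier. We write $\Gamma/\Delta$ for the graph obtained by collapsing all of $\Delta$ to one point.

\begin{lem}\label{lem:inner}
If $\Gamma\neq\Delta$, the reduced labels of any family of edge paths of polynomial length in $\Delta$ have a base whose blocks have length at most $\epsilon$.
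\end{lem}
\begin{proof}
Suppose that a component of $\Delta$ has rank $r$. Then an edge outside $\Delta$ separates $\Gamma$, with a tree on one side. If this tree contains the base vertex, then $g_1$ is not cyclically reduced. If it does not, then some $g_i$ is not reduced. So all components of $\Delta$ have rank less than $r$.

Choose a maximal tree in each component. The induction hypothesis and Corollary \ref{cor:prod} give a base for the reduced labels of our paths and of all their subpaths. They therefore give a base for the segments of the corresponding products. Each segment is a factor of an edge label, so each block that is used has a period at most $\epsilon$. Such a block is a polynomial power of a word of length at most $\epsilon$, followed by another word of length at most $\epsilon$. Finally, the reduced label of each path is a concatenation of polynomially many segments.
\end{proof}

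\begin{prop}\label{prop:fold}
Let $(\Gamma,\Delta)$ be a carrier with $\Gamma\neq\Delta$. Then either $\W$ has a base, or there is a carrier $(\Gamma',\Delta')$ such that
\[\rk(\Gamma'/\Delta')=\rk(\Gamma/\Delta),\qquad b_1(\Delta')=b_1(\Delta),\]
and $\Gamma'/\Delta'$ has an embedded cycle all of whose edge labels have length at most $\epsilon$.
\end{prop}
\begin{proof}
Regard the members of $\W$ as loops in $\Gamma$, by means of the $\xi_i$.

\emph{Step 1: the folds.} Subdivide $\Gamma$ into \emph{unit edges} labeled by letters. Completely fold each component of $\Delta$. Call the result $\Db$, and the resulting quotient of $\Gamma$ call $\Gamma_0$. We construct maps $\Gamma_0\to\Gamma_1\to\cdots$ which are products of Stallings folds, are homotopy equivalences, and embed $\Db$.

Points outside $\Db$ are \emph{outer}. In each $\Gamma_s$ the tightened loop $\xi_i$ reads the reduced word $g_i$, and these loops cover all outer points. So no outer vertex has valence one. The outer part therefore consists of \emph{arcs}, that is, maximal paths whose interior points are outer of valence two. Their labels are reduced, and their number is bounded independently of $s$. An arc is \emph{long} if it has more than $\epsilon$ unit edges.

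If the arcs that are not long contain a cycle of $\Gamma_s/\Db$, we stop. Otherwise remove a middle unit edge from each long arc, and call the resulting graph $\Theta$. Each component of $\Theta$ is a tree, or a component of $\Db$ with trees attached. In particular its fundamental group injects into $F$.

Tighten the loops of $\W$ in $\Gamma_s$ and freely reduce their labels. If no middle edge cancels, we stop. Otherwise choose an innermost cancelling pair that involves a middle edge. The subpath $\gamma$ strictly between the two members of the pair is immersed, lies in $\Theta$, and has trivial label. It contains half of a long arc, because arcs have reduced labels. Let $\Gamma_{s+1}$ be obtained by identifying the cancelling pairs of unit edges of $\gamma$.

These identifications are Stallings folds inside $\Theta$. By injectivity of the fundamental groups they are homotopy equivalences. They embed $\Db$, since each of its components embeds in the covering of the rose that it determines. Thus the image of $\Theta$ again consists of trees and of components of $\Db$ with trees attached.

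No unit edge cancels in $\gamma$ against its own reverse, since the path between them would be a nontrivial loop in $\Theta$ with trivial label. So the number of outer unit edges drops by at least $\epsilon/6$. The process therefore stops after polynomially many steps.

\emph{Step 2: identified points are not far apart.} Let $G=\pi_1(\Gamma_0)$. Let $\Gh$ be the covering of $\Gamma$ corresponding to the kernel of $\pi_1(\Gamma)\to G$, with the metric $d$ in which the original edges of $\Gamma$ have length one. Let $T_s$ be the universal covering of $\Gamma_s$, and let $f_s:\Gh\to T_s$ be the natural $G$-map.

Every edge of $\Gh$ not lying over $\Delta$ separates $\Gh$, because $f_0$ is one-to-one over its interior. So the components $D$ of the preimage of $\Delta$ are convex. Their images $T_D$ are the distinct components of the preimage of $\Db$, and do not change with $s$.

We claim that there is a polynomial $K$, independent of $s$, which bounds the lengths of the loops of $\W$ and satisfies
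\begin{equation}\label{eqn:fiber}
\mathrm{diam}\,f_s^{-1}(p)\leq K\quad\text{for every outer point }p\in T_s.
\end{equation}
Indeed, the tightened loop $\xi_i$ crosses middle edges at most $|g_i|/\epsilon$ times. Between crossings it visits each outer point of $\Theta$, or of the folded image of $\Theta$, at most twice. So the fiber has polynomial cardinality. Moreover every identification made so far joins the images of two points on a common lift of a loop of $\W$. The fiber is connected by such pairs, and (\ref{eqn:fiber}) follows.

Say that a point $x\in\Gh$ with $f_s(x)\in T_D$ is \emph{$R$-close} if
\begin{itemize}
\item[(a)] $f_s(x)=f_s(y)$ for some $y\in D$ with $d(x,y)\leq R$; or
\item[(b)] $f_s(x)$ lies on the axis of some $g\neq1$ which stabilizes $D$ and satisfies $d(x,gx)\leq R$.
\end{itemize}
If $x$ is $R$-close and $f_s(x')=f_s(x)$, then $x'$ is $(R+2d(x,x'))$-close. For $s=0$ all points mapped into the trees $T_D$ are $0$-close. We show that each step increases $R$ by at most a bounded multiple of $K$.

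Suppose that $f_s(x)$ is outer and $z=f_{s+1}(x)\in T_D$. Take a shortest chain $f_s(x)=p_0,p_1,\ldots,p_l=z$ in $T_s$ such that all the $p_i$ map to $z$ and consecutive points lie on a common lift of $\gamma$. All but the last are outer. By (\ref{eqn:fiber}), $x$ is within $2lK$ of $f_s^{-1}(z)$. So we are done whenever $l$ is bounded.

The lift of $\Theta$ containing $T_D$ is the union of $T_D$ and of finite trees. Call the components of the complement of $T_D$ in it \emph{branches}. A lift of $\gamma$ meets at most two branches. If it does not meet two branches in the same orbit, then each branch meets at most one lift, and $l=1$.

Otherwise let $B$ be the branch containing $p_0$. There is a lift $\tilde\gamma$ that runs from $B$ to $gB$, where $g\neq1$ stabilizes $D$, and the only lifts meeting $B$ are $\tilde\gamma$ and $g^{-1}\tilde\gamma$. Thus $p_0,\ldots,p_{l-1}$ lie in translates $g^iB$. Translating them back gives $l$ points of $B$ which map into the orbit $\langle g\rangle z$. They are distinct since $G$ acts freely on $T_{s+1}$.

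If $z$ is not on the axis of $g$, a geodesic contains at most two points of this orbit. As $B$ is a union of boundedly many paths with reduced labels, $l$ is bounded. Suppose then that $z$ is on the axis. One of $\tilde\gamma$ and $g^{-1}\tilde\gamma$ contains $p_0$, a point $b$ of the unit edge joining $B$ to $T_D$, and one of $g^{\pm1}b$. By (\ref{eqn:fiber}) this gives $d(x,gx)\leq6K$, so (b) holds.

It follows that, when the process stops, all points mapped into the trees $T_D$ are $R$-close for a polynomial $R$.

\emph{Step 3: the new carrier.} Let $\Gamma_s$ be the last graph. For each end of an arc lying on $\Db$, choose a unit edge of $\Gh$ mapping to the last unit edge at that end. Let $x$ be its corresponding endpoint, so that $f_s(x)\in T_D$. We find an \emph{attaching point} with image $f_s(x)$ at polynomial distance from $x$.

In case (a) we take $y$. In case (b), let $y$ be the point of $D$ nearest to $x$. A shortest path from $x$ to $gx$ passes through $y$ and $gy$, and the image of the part between them covers a fundamental domain of the axis of $g$. This domain is at moderate distance from $f_s(x)$ in $T_D$. If the translation length of $g$ exceeds $\epsilon$, we translate by a polynomial power of $g$ and are back in case (a). If not, we attach a new edge to a point of that part whose image is on the axis. We label it by the portion of the axis leading to $f_s(x)$, and take its free end. This label is moderate and has a period at most $\epsilon$.

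Make these choices equivariantly. They produce a graph $\Delta'$, obtained from $\Delta$ by boundedly many subdivisions and new pendant edges. Let $\Gamma'$ be the union of $\Delta'$ and the arcs of $\Gamma_s$, joined at the attaching points. Counting Euler characteristics shows that $\Gamma'$ has rank $r$ and that the two equalities in the statement hold.

Consider a maximal subpath in $\Db$, possibly a point, of a tightened loop of $\W$, and lift it to some $T_D$. The outer unit edges before and after it are images of unit edges on one lift of the original loop. By (\ref{eqn:fiber}), the corresponding attaching points are at polynomial distance. The same holds if an end of the subpath is an end of the loop. By convexity of $D$, the two points are joined by a path of polynomial length lying over $\Delta'$. Its reduced label is the label of our subpath.

Hence the tightened loops of $\W$ are represented by loops of polynomial length in $\Gamma'$. In particular $(\Gamma',\Delta')$ is a carrier. If we stopped for the first reason, it has the required cycle.

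If we stopped for the second reason, each member of $\W$ is a concatenation of polynomially many letters of middle edges and reduced labels of immersed paths in $\Theta$. Each such path consists of at most two outer paths, taken from a bounded set, and at most one of the subpaths in $\Db$ just considered. By Lemma \ref{lem:inner} and Corollary \ref{cor:prod}, $\W$ has a base.
\end{proof}

\begin{cor}\label{cor:mesh}
Either $\W$ has a base, or $\{g_1,\ldots,g_r\}$ has a base whose blocks have length at most $\epsilon$.
\end{cor}
\begin{proof}
Start with the rose and apply Proposition \ref{prop:fold}. If the cycle contains all edges outside $\Delta'$, then Lemma \ref{lem:inner} gives the second alternative. Otherwise add the edges of the cycle to $\Delta'$ and repeat. This adds either a disjoint circle or a path with both ends in $\Delta'$, so it lowers $\rk(\Gamma'/\Delta')-b_1(\Delta')$. That number starts at $r$ and is at least $-r$, so there are boundedly many repetitions.
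\end{proof}

\subsection{Long overlaps}

\begin{proof}[Proof of Theorem \ref{thm:base}]
Consider the trees of the products in $\W$. By Lemma \ref{lem:tame}, applied to all subproducts, the distances between nodes are tame. Let $\lambda$ be given by Lemma \ref{lem:gap}(i), and put $\epsilon=\lambda/n$. By Corollary \ref{cor:mesh} we may assume that the labels of the sides have a base with blocks of length at most $\epsilon$. For each block $Y$, let $z_Y$ be its prefix from Lemma \ref{lem:words}(i), with a chosen critical position.

\emph{Claim: whenever two sides $\sigma,\sigma'$ overlap in length at least $\lambda$, we can choose a point $P$ in the overlap so that the parts into which $P$ cuts $\sigma$ and $\sigma'$ form a family with a base.}

Orient the two sides coherently. Start with a block occurrence $Y$ near the middle of the overlap, and let $P$ be the critical position of $z_Y$ in it. If, on the other side, $P$ is interior to a block of larger least period, replace $Y$ by that block and repeat. There are boundedly many moves, each of length at most $\epsilon$, so all these blocks lie in the overlap.

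At the end, $P$ is at a fixed position of a block $Y$ on one side. On the other side we may assume that $P$ is interior to a block $Y'$ with $\per(Y')\leq\per(Y)$. By Lemma \ref{lem:words}(iii), there are boundedly many possible positions within $|z_Y|$ of an end of $Y'$.

At any other position, $z_Y$ is a factor of $Y'$. Then $Y$ and $Y'$ have the same least period $p$, and the position is determined modulo $p$. If $p$ is not negligible, each part of $Y'$ is made of a fixed word and a polynomial power of a fixed word of length $p$. If $p$ is negligible, the parts are runs. Their lengths are tame, being combinations of lengths of blocks and constants, a critical position, and distances between nodes. So Lemma \ref{lem:gap}(ii) applies, and the claim is proved.

Apply Proposition \ref{prop:prefix} in both directions from $P$. We find that the parts into which the endpoints of $\sigma\cap\sigma'$ cut $\sigma$ have a base.

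Now let $c$ be a node on a side $\sigma$, at non-negligible distance from its ends. Some $o_l$ projects to $c$ on $\sigma$. So there are two consecutive points $o_j$, one of which projects negligibly close to $c$ while the other does not. The side $\sigma'$ between them overlaps $\sigma$ in length at least $\lambda$, and an endpoint of the overlap is negligibly close to $c$.

By Corollary \ref{cor:prod}, the initial parts of sides ending at arbitrary nodes therefore have a base, and so do the segments. Each member of $\W$ is a concatenation of polynomially many segments.
\end{proof}

\section{Minimal solutions}\label{sec:min}

The arguments of this section apply both to free groups and to free monoids.

\subsection{Two reductions}

\begin{lem}\label{lem:exp}
For every $b$ there is $C$ with the following property. Consider a tight literal system with $b$ blocks, whose expressions have at most $N\geq1$ occurrences of blocks and constants of length at most $m$. Then a factor of a block with period $p$ has length at most $(2N)^C(p+m)$.
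\end{lem}
\begin{proof}
Call a maximal factor of period $p$ a \emph{stretch} if its length is at least $2p$. Two stretches overlap in fewer than $p$ letters. So their \emph{cores}, obtained by removing $p$ letters at each end, are disjoint. The result of deleting $py$ consecutive letters from a core does not depend on where they are deleted.

Let $R_1,\ldots,R_d$, with $d\leq2b$, be the stretches of blocks that are prefixes or suffixes of their blocks. Put $x_i=\lfloor|R_i|/p\rfloor-2$. Call the other stretches of blocks \emph{inner}. A stretch $R$ of an expression in the system is \emph{exposed} if it is not an inner stretch of a block occurrence. For such an $R$ let $f_R(y)=\sum m_iy_i$, where $m_i$ counts the block occurrences whose copy of $R_i$ lies in $R$. Then
\begin{equation}\label{eqn:stretch}
0\leq|R|-pf_R(x)\leq(N+1)(3p+m).
\end{equation}

Suppose that $y\neq0$ is an integer vector with $0\leq y\leq x$, and that $f_R(y)=f_{R'}(y)$ whenever $|R|=|R'|$. Put $\theta(|R|)=f_R(y)$ for exposed $R$, and $\theta=0$ on all other lengths. Delete $py_i$ letters from the core of each $R_i$, and $p\,\theta(|R|)$ letters from the core of each inner stretch $R$. The effect on an expression is to delete $p\,\theta(|R|)$ letters from the core of every stretch $R$. This depends only on the word spelled, so the equalities persist. Tightness therefore excludes such a $y$.

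Consider the polyhedron of all real $y\geq0$ such that
\[f_R(y)-f_{R'}(y)=f_R(x)-f_{R'}(x)\quad\text{whenever }|R|=|R'|.\]
Its point $x$ is a convex combination of vertices plus a nonnegative combination of at most $d$ primitive integer vectors along extreme rays. By the last paragraph, the coefficients of these vectors are less than $1$. Cramer's rule and (\ref{eqn:stretch}) now give $x_i\leq(2N)^{C'}(1+m/p)$, with $C'$ depending only on $b$. This bounds the $R_i$ and all exposed stretches.

Finally, every inner stretch has the length of an exposed one. Otherwise we could delete $p$ letters from all inner stretches of that length.
\end{proof}

\begin{lem}\label{lem:bounded}
A solvable system $\Sigma$ with boundedly many occurrences of unknowns and negligible coefficients has a negligible solution.
\end{lem}
\begin{proof}
Let $m\geq1$ be a negligible bound on the lengths of the coefficients, and take a minimal solution. Treating each coefficient as a single factor, we get trees with boundedly many segments. Make a segment a constant if its length divided by $m$ is bounded, and a block otherwise. For word equations do this with the values of the unknowns. After multiplying $m$ by a bounded factor, we have a tight literal system with boundedly many occurrences of blocks and with constants of length at most $m$.

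By Lemma \ref{lem:exp} there is a bounded multiple $\delta$ of $m$ such that all factors of length $\delta$ of the blocks have least period at least $m$. Write each block as $Y=\alpha Y^\circ\beta$ with $|\alpha|=|\beta|=\delta$. Cut the words of the system at both ends of every occurrence of one of the words $\alpha^{\pm1},\beta^{\pm1}$.

Every occurrence of $Y^\circ$ begins and ends at a cut, and is cut in the same way. The remaining parts of an expression have total length a bounded multiple of $m$. They contain boundedly many cuts, since two occurrences of the same $\alpha^{\pm1}$ or $\beta^{\pm1}$ are at least $m$ apart.

Regard the distinct pieces as letters, inverse pieces being inverse letters. No piece is its own inverse, since pieces are reduced and nonempty. We obtain a solvable system of bounded size in the unknowns $Y^\circ$ over the free group, or monoid, on the pieces. Erasing the letters that do not occur in its coefficients preserves solutions. Up to renaming there are only finitely many systems of a given size. So this one has a solution of bounded length in the letters of its coefficients.

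Replace these letters by the words they stand for. By Lemma \ref{lem:assoc} we get a solution of $\Sigma$ whose length is a bounded multiple of $m$.
\end{proof}

\subsection{The length of a minimal solution}

\begin{thm}\label{thm:length}
For every $k$ and every free group $F$ of finite rank there is a constant $c$ such that every solvable system of size $n$ in $k$ unknowns over $F$ has a solution of length at most $n^c$. The same holds for systems of word equations over any alphabet, with $c$ depending only on $k$.
\end{thm}
\begin{proof}
Suppose not. Then there are systems $S_j$ of size $n_j$ whose minimal solutions $h_j$ have length $L_j>n_j^{\,j}$. Up to renaming letters there are finitely many systems of each size, so $n_j\to\infty$. We adopt the conventions of Section \ref{sec:orders}.

In the group case, apply Theorem \ref{thm:base} to the elements $h(x_i)$ together with the letters of $A$, and to all subwords of the equations. By Corollary \ref{cor:prod} the segments of the trees of the equations have a base. For word equations the words $h(x_i)$ themselves form a base. In either case we get a tight associated literal system with boundedly many blocks, polynomially many occurrences, and negligible constants. Its blocks are not negligible, so by Lemma \ref{lem:exp} neither are their least periods.

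Choose a non-negligible integer $\delta$ such that these periods are at least $3\delta$. In each block choose a marker of length $\delta$ and least period greater than $\delta/3$. Cut the words of the system at both ends of every occurrence of a marker or its inverse. This rule depends only on the word and commutes with inversion. It gives polynomially many pieces, and every block occurrence has a cut in its interior.

The cuts in the interval $[\delta,|Y|-\delta]$ of a block $Y$ depend only on $Y$. If there are any, let $Y^\circ$ be the factor between the first and the last. The other cuts in occurrences of $Y$ take few values, by Lemma \ref{lem:words}(iii), as in Step 1 of Proposition \ref{prop:prefix}. So we can split the rest of $Y$ into boundedly many \emph{new blocks} and negligible constants, in such a way that no cut ever falls in the interior of a new block.

An occurrence of a piece either lies in an occurrence of some $(Y^\circ)^{\pm1}$, or has an expression with boundedly many occurrences of new blocks. Call it \emph{special} in the latter case. Let $\Sigma$ be the system whose unknowns are the new blocks, and which states that two special occurrences are equal, or inverse, whenever they spell equal, or inverse, words. It is solvable and its coefficients are negligible.

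We claim that $\Sigma$ is equivalent to a bounded subsystem. Write its equations in the form $c_0y_1c_1\cdots y_sc_s=1$, where the $y_i$ are unknowns or their inverses. For word equations we do this in the free group containing $A^*$. There are boundedly many sequences $(y_1,\ldots,y_s)$. Fix one, and fix values of the unknowns. The image of the left side under the faithful representation (\ref{eqn:rho}) is then a linear function of
\[\rho(c_0)\otimes\cdots\otimes\rho(c_s)\in\Q(t)^{4^{s+1}}.\]
So it suffices to keep at most $4^{s+1}+1$ equations for this sequence, chosen so that their tensors have the same affine span as all the tensors. This proves the claim.

By Lemma \ref{lem:bounded}, $\Sigma$ has a negligible solution $\psi$. If a piece or its inverse has a special occurrence, $\psi$ gives it a well defined value. Give all other pieces the value $1$. Assign to $Y^\circ$ the product of the values of its pieces. Together with $\psi$, this assigns a negligible value to each original block.

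The value of each expression in the literal system is now the product of the values of its pieces. This depends only on the word that the expression spelled, so all the equalities hold. By Lemma \ref{lem:assoc}, $S$ has a negligible solution. Its length is less than $L$, which contradicts minimality.
\end{proof}

\subsection{Finding a solution}

There are exponentially many words of length $n^c$, so Theorem \ref{thm:length} does not yet give a fast algorithm. As in \cite{PR}, we enumerate lengths and then fill in the letters.

\begin{thm}\label{thm:time}
For fixed $k$ and $F$ there is a deterministic polynomial time algorithm which decides whether a system in $k$ unknowns over $F$ has a solution, and finds one if it does. The same holds for systems of word equations in $k$ unknowns.
\end{thm}
\begin{proof}
Let $h$ be a solution over $F$ of length at most $n^c$. Its \emph{table} is the list of the numbers $|h(w)|$, where $w$ runs over the subwords of the equations. These numbers are at most $B=n^{c+1}$.

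The table determines the trees of the equations, without their labels, and the paths in them. Two letters, of the words $h(x_i)$ or of the coefficients, that run over the same unit edge must be equal or inverse. Propagate the letters of the coefficients along these relations, and erase all letters that are not reached. This labels the trees consistently, so it gives a solution. It is therefore enough to produce a polynomial list of tables that includes the table of $h$. We carry out this procedure for each of them and test the result.

Let $\|\cdot\|^2$ be the sum of the squares of the entries of a matrix. There is $C>1$, depending only on $F$, such that the leading coefficient of $\rho(g)$ has norm at least $C^{-|g|}$, and the norms of all its coefficients sum to at most $2C^{|g|}$. Specialize $t$ to $2^{c'B}$ for a large enough constant $c'$. Then
\[t^{2|g|-1}<\|\rho(g)\|^2<t^{2|g|+1}\qquad\text{whenever }|g|\leq B.\]

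Replace each $x_i$ by a matrix of four real variables, and $x_i^{-1}$ by its adjugate. The table of $h$ is determined by the signs of the polynomials
\[\|\rho(w)\|^2-t^{2l+1},\qquad 0\leq l\leq B,\]
at one point of $\mathbb{R}^{4k}$. Their number, their degrees and the bit sizes of their rational coefficients are polynomial in $n$. For a fixed number of variables, all realizable sign vectors of such a list can be computed in polynomial time, for instance by cylindrical algebraic decomposition \cite[Chapter 11]{BPR}. This gives the required list.

For word equations we enumerate the lengths $|h(x_i)|\leq n^c$, and propagate letters between corresponding positions on the two sides of each equation.
\end{proof}

The first part of the next corollary extends the rank two result of \cite{Ci} to all ranks. Retracts had been recognized by means of Makanin's algorithm (see \cite{Ve}).

\begin{cor}
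Fix a free group $F$ of finite rank. One can decide in polynomial time whether some endomorphism of $F$ sends a given tuple $(w_1,\ldots,w_m)$ to a given tuple $(u_1,\ldots,u_m)$. One can also decide in polynomial time whether a given finitely generated subgroup $H$ is a retract of $F$.
\end{cor}
\begin{proof}
Let $k=\rk(F)$. The first problem is the system $w_i(x_1,\ldots,x_k)=u_i$. For the second, compute a basis $w_1,\ldots,w_m$ of $H$ from its Stallings graph. Then $H$ is a retract if and only if $m\leq k$ and the system $w_i(x_1,\ldots,x_k)=b_i$ is solvable in the free group on $b_1,\ldots,b_m$.
\end{proof}

\section{An Example}

The exponent in Theorem \ref{thm:length} cannot be chosen independently of the number of unknowns.

\begin{prop}
If $F$ is nontrivial, the constant $c$ of Theorem \ref{thm:length} is at least $k$. The same holds for word equations.
\end{prop}
\begin{proof}
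Let $a\in A$. The system
\[x_1=a^m,\qquad x_2=x_1^m,\qquad\ldots,\qquad x_k=x_{k-1}^m\]
has size $k(m+1)$, and in its only solution $x_k$ has length $m^k$. Now let $m\to\infty$.
\end{proof}

We do not know whether a bound of the form $C(k)\,n^k$ always holds.

\end{document}
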